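\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathcal A}
\newcommand{\BB}{\mathbf B}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\avg}{avg}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{The universal traveling salesman problem on the planar grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A universal tour is a linear order on a set of sites, fixed in advance, in which every requested subset is visited. Its competitive ratio is the largest factor by which it can exceed the shortest route. For the $N\times N$ grid, the optimal ratio was known to lie between the orders $(\log N/\log\log N)^{1/6}$ and $\log N/\log\log N$. We show that it is $(\log N)^{2/3+o(1)}$.

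The main result is the lower bound $c(\log N)^{2/3}(\log\log N)^{-5/3}$, valid for every order. We treat the order as a hierarchical environment, in which a path is rewarded at each scale for making the tour backtrack. This defines a decreasing sequence of metrics, and we prove that a penalized area of their dual balls drops by a definite amount at every scale. An order built from slowly rotating strips shows that the exponent $2/3$ is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A recurring question in combinatorial optimization is how much one loses by committing to a solution before the input is known. For routing, the simplest commitment is a single master tour of all possible sites. Each request is then served by skipping the sites that were not requested. This paper determines the loss for the planar grid, up to a power of $\log\log N$.

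\begin{definition}[Universal tours]
Let $\prec$ be a linear order on $[N]^2=\{1,\dots,N\}^2$. For a subset $S=\{p_1\prec\dots\prec p_s\}$ with $s\ge2$, call the pairs $(p_i,p_{i+1})$ its \emph{steps}, and put
\[
\cost(S)=\sum_{i<s}|p_{i+1}-p_i|.
\]
Let $\tsp(S)$ be the length of the shortest path through $S$. The \emph{competitive ratio} of $\prec$ is $\max_S\cost(S)/\tsp(S)$. We write $\mathsf R_N$ for its minimum over all orders.
\end{definition}

\subsection*{Space-filling curves and backtracks}
Platzman and Bartholdi \cite{PB} ordered the plane along a space-filling curve and obtained $\mathsf R_N=O(\log N)$. Bertsimas and Grigni \cite{BG} showed that this analysis is tight. Their example is a line along which the curve backtracks at every scale, and they conjectured that no order does better. Hajiaghayi, Kleinberg and Leighton \cite{HKL} proved the first unbounded lower bound for arbitrary orders. Christodoulou and Sgouritsa \cite{CS} later disproved the conjecture for the grid. Together these two papers give
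\begin{equation}\label{eq:known}
c\Bigl(\frac{\log N}{\log\log N}\Bigr)^{1/6}\le \mathsf R_N\le C\,\frac{\log N}{\log\log N}.
\end{equation}

A related problem fixes one order on the whole unit square and measures its ratio in terms of $n=|S|$. There, Eades and Mestre \cite{EM} proved a logarithmic lower bound for hierarchical orders. Kravaris \cite{Kra} proved the bound $c\sqrt{\log n/\log\log n}$ for all orders, with $c$ depending on the order. He notes that his argument gives no improvement for the grid, and records the gap \eqref{eq:known} as open. For other metric spaces see \cite{JLNRS,BCK,ErM}.

\subsection*{Paths in hierarchical environments}
Our starting point is the work of Ganguly, Ginsburg and Nam \cite{GGN} on last passage percolation. They build a path through scales separated by polylogarithmic factors, bending it slightly at each scale to collect that scale's reward. Their key observation is that the slopes cancel, so that a bend of angle $\beta$ costs only $\beta^2$. Quadratic costs also drive the earlier constructions in \cite{LS,DG}. We apply this idea with backtracks as the rewards. The new difficulty is that the environment is chosen by an adversary, so neither independence nor stationarity is available.

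\subsection{Main results}

\begin{maintheorem}[Lower bound]\label{thm:lower}
There is $c>0$ such that for all large $N$ and every linear order on $[N]^2$, some set $S\subset[N]^2$ satisfies
\[
\cost(S)\ge c\,\frac{(\log N)^{2/3}}{(\log\log N)^{5/3}}\,\tsp(S).
\]
\end{maintheorem}

The next statement has a much shorter proof. We include it to show that the exponent in Theorem \ref{thm:lower} cannot be improved.

\begin{maintheorem}[Sharpness of the exponent]\label{thm:upper}
There is $C>0$ such that $\mathsf R_N\le C(\log N)^{2/3}$ for all large $N$.
\end{maintheorem}

\begin{remark}
It follows that $\log\mathsf R_N/\log\log N\to2/3$. We do not know whether the factor $(\log\log N)^{5/3}$ can be removed.
\end{remark}

\begin{remark}
By restriction, Theorem \ref{thm:lower} also holds on $[N]^d$ for every $d\ge2$. Likewise, every order on the unit square has a set of at most $n$ points with ratio at least $c(\log n)^{2/3}(\log\log n)^{-5/3}$. Here $c$ is absolute, so the order may depend on $n$.
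\end{remark}

\subsection*{Organization}
Section \ref{sec:ideas} outlines the arguments, and Section \ref{sec:prelim} collects preliminary lemmas. Section \ref{sec:metric} constructs the metrics. Section \ref{sec:potential} proves Theorem \ref{thm:lower}, and Section \ref{sec:upper} proves Theorem \ref{thm:upper}.

\section{Proof ideas}\label{sec:ideas}

This section is heuristic, and nothing in it is used later.

Let $S$ be the set of grid points along a curve. If the order changes its direction along a piece of length $l$, the tour pays about $l$ extra. These payments add up over locations and scales. Reversing a segment reverses the direction in which the order runs along it. So as a segment turns through half a circle, it passes a critical direction where the order switches. A segment within angle $\beta$ of that direction can be bent by $\beta$ so as to contain a backtrack. As in \cite{GGN}, this lengthens it by a factor $1+O(\beta^2)$.

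If we bend every segment at each of the $m=\log N$ scales, we can afford $\beta=m^{-1/2}$. A fraction $\beta$ of the bends succeed, so the gain is $m^{1/2}$. If we bend only the promising segments, a scale costs $\beta^3$. Then we can afford $\beta=m^{-1/3}$, and the gain is $m^{2/3}$.

Selective bending, however, biases the distribution of the segments. The order can place its later critical directions where few segments remain, and it can vary them from place to place. We therefore do not construct the curve explicitly. Instead we discount every backtrack of size $l$ by $\eta l$, where $\eta\approx\beta^2$, and study the resulting shortest-path metrics. If the competitive ratio is at most $c/\eta$, these remain close to the Euclidean metric.

Suppose for a moment that each metric were a norm. Its dual ball is a convex body, and each new scale cuts off a cap of height $\eta$. We round the body by adding a fixed strictly convex term to the norm. Then such a cap has area at least of order $\eta^{3/2}$, as in classical polygonal approximation \cite{Dud}. There is room for only $\eta^{-3/2}$ scales, which gives $1/\eta\gtrsim m^{2/3}$.

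Our metrics are not norms, so we replace the dual ball by a polygon whose vertices are Lipschitz functions. Its area is an integral of Jacobians, and is therefore additive under subdivision of the plane. This is the mechanism behind the inequality of Burago and Ivanov \cite{BI} for the area of Finsler tori. We prove the form we need directly, using the order-preserving property familiar from Aubry--Mather theory \cite{Ban}.

To cut a cap, we need nearly optimal paths from a typical point for essentially all sides of the polygon at once. The level sets of the differences of adjacent vertices supply them, provided these level sets are evenly spread. To ensure this we subtract from the area a concave function of the side lengths. An uneven distribution then lowers the potential from one scale to the next, just as a cap does.

For Theorem \ref{thm:upper}, we let the critical direction rotate by $\pi/M$ per scale. A straight line meets it $m/M$ times. By the quadratic cost of bending, a curve can gain only $M^2$ more by steering.

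\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
The letters $C,c$ denote positive absolute constants that may change from line to line, and $O(\cdot)$ has the same meaning. Throughout, $N$ is large, $m=\log N$ and $L=\log m$, with natural logarithms. We call the first coordinate of the plane \emph{time} and the second \emph{height}.

\subsection{Monge kernels}
A \emph{kernel of width $T$} is a function $B:\R^2\to\R$ with the following properties. It is $10$-Lipschitz in each variable, $B(z,z)\le40T$, and $B(a,z)\ge10|z-a|$ with equality when $|z-a|\ge8T$. A function $B$ is \emph{Monge} if
\[
B(a,z)+B(a',z')\le B(a,z')+B(a',z)\qquad\text{for }a\le a',\ z\le z'.
\]
For a kernel $B$ and $10$-Lipschitz functions $u,v$, put
\[
\T u(z)=\min_a\{u(a)+B(a,z)\},\qquad \T^*v(a)=\max_z\{v(z)-B(a,z)\}.
\]
Both extrema are attained within distance $8T$. We have $u\le\T u\le u+40T$ and $v-40T\le\T^*v\le v$, and both operators fix the functions $y\mapsto\pm10y$. The \emph{slack} of $u$ on $(a,z)$ is
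\[
s(a,z)=B(a,z)+u(a)-\T u(z)\ge0.
\]

\begin{lemma}\label{lem:monge}
Let $B$ be a Monge kernel. Let $u,u'$ be $10$-Lipschitz with $g=u'-u$ nondecreasing, and put $g^+=\T u'-\T u$.
\begin{enumerate}[label=(\roman*)]
\item $g^+$ is nondecreasing, and so is $\T^*u'-\T^*u$.
\item If $a$ attains $\T u(z)$ then $g^+(z)\le g(a)$. If $a$ attains $\T u'(z)$ then $g^+(z)\ge g(a)$. In particular,
\begin{equation}\label{eq:speed}
g(z-8T)\le g^+(z)\le g(z+8T).
\end{equation}
\item If $s(a,z)=0$ and $(a'-a)(z-z')\ge0$, then $s(a',z)\le s(a',z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z<z'$, let $a$ attain $\T u(z)$, and let $a'$ attain $\T u'(z')$. We need $\T u'(z)+\T u(z')\le\T u'(z')+\T u(z)$. If $a\le a'$, test the two minima on the left with $a$ and $a'$ respectively, and use $g(a)\le g(a')$. Otherwise test them with $a'$ and $a$, and use the Monge inequality. For $\T^*$, change signs and transpose the kernel. For (ii), test the other minimum with the same $a$. Part (iii) is the Monge inequality for $s$, together with $s\ge0$.
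\end{proof}

By (i), the product $\min_b\{B(a,b)+B'(b,z)\}$ of two Monge kernels is a Monge kernel. Its width is the sum of the widths.

\subsection{Fans and areas}
A \emph{fan} on an interval $I$ is a tuple of functions $u=(u_0,\dots,u_n)$ such that $u_0(y)=-10y$, $u_n(y)=10y$, and each $u_j-u_{j-1}$ is nondecreasing. We call $u_j$ the $j$th \emph{vertex} and $u_j-u_{j-1}$ the $j$th \emph{class}. The \emph{mass} of a class is its increase over $I$, divided by $|I|$. The masses sum to $20$ and the vertices are $10$-Lipschitz. For a Monge kernel, $\T$ and $\T^*$ map fans on $\R$ to fans.

For pairs of functions $X=(X^-,X^+)$ and $Y=(Y^-,Y^+)$, define the antisymmetric form
\[
[X,Y]=\tfrac12\int_I(X^+-X^-)\,d(Y^-+Y^+)-\tfrac12\int_I(Y^+-Y^-)\,d(X^-+X^+).
\]
For two fans $u,v$ with the same $n$, put $f_j=(u_j,v_j)$ and $g_j=f_j-f_{j-1}$. Their \emph{area} is
\begin{equation}\label{eq:area}
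\A_I(u,v)=\sum_{j=1}^n[f_{j-1},f_j]
=\tfrac12\sum_{j=1}^{n-1}\int_I(v_j-u_j)\,d\bigl((u+v)_{j+1}-(u+v)_{j-1}\bigr).
\end{equation}
It is additive in $I$. The measures on the right, with the factor $\frac12$, are nonnegative and have total density at most $40$.

\begin{lemma}\label{lem:area}
Let $u,v,w$ be fans with the same $n$, and let $\|\cdot\|$ be the supremum norm over all vertices.
\begin{enumerate}[label=(\roman*)]
\item If $u\le v$, then $\A_I(u,v)\ge\frac12\sum_j\int_I(v_j-u_j)\,d(v_{j+1}-v_{j-1})$.
\item $\A_I(u,w)=\A_I(u,v)+\A_I(v,w)+O(n\|v-u\|\,\|w-v\|)$.
\item Inserting the vertex $\frac12(f_{j-1}+f_j)$ does not change the area. Deleting the vertex $f_j$ lowers it by $[g_j,g_{j+1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iii) follow from the two expressions in \eqref{eq:area}. For (ii), put $X=v-u$ and $Y=w-v$, which vanish for $j=0,n$. Then
\[
\A_I(u,w)-\A_I(u,v)-\A_I(v,w)=\tfrac12\sum_j\int_I d\bigl(X_jY_{j+1}-X_jY_{j-1}\bigr),
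\]
which is a boundary term.
\end{proof}

\section{A multi-scale metric}\label{sec:metric}

Until the end of Section \ref{sec:potential}, we fix an order and suppose that its competitive ratio is at most
\[
\lambda=c_*m^{2/3}L^{-5/3}.
\]
We will reach a contradiction when $c_*$ is small. No other constant depends on $c_*$. Put $\eta=c_1/\lambda$, with $c_1$ a small absolute constant, and
\[
Z=4\lceil m^{10}\rceil,\qquad l_k=Z^{6k},\qquad r_k=Z^3l_k,\qquad h_k=Z^4l_k.
\]
Let $K$ be the largest integer with $h_K\le N/3$, so that $K\ge cm/L$. Translate the grid by an integer vector so that the square $R=[0,h_K]^2$ lies inside it, at distance at least $N/4$ from its boundary.

\subsection{Multi-scale construction}
For $x\in\R^2$, let $\pi(x)$ be a nearest grid point. The \emph{rank} of an arc is the earliest of the points $\pi(x)$ with $x$ on the arc.

A \emph{$0$-chain} is a polygonal path, and its price is its length. Suppose that $(k-1)$-chains have been defined, and let $D_{k-1}(x,x')$ be the least price of one from $x$ to $x'$. For each pair of distinct points of $\Z^2$, fix an optimal $(k-1)$-chain, the same one in both directions. Cut its curve into two halves of equal length. Define the \emph{color} $\chi_k(x,x')$ to be $+1$, $0$ or $-1$ according as the rank of the half at $x$ precedes, equals or follows the rank of the other half. Thus $\chi_k(x',x)=-\chi_k(x,x')$.

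\begin{definition}[Links]
Let $x,x',x''\in\Z^2$ with $|x-x'|,|x'-x''|\in[l_k,4l_k]$. Suppose that $\chi_k(x,x')$ and $\chi_k(x',x'')$ are not the same nonzero color, and that the two chosen $(k-1)$-chains lie in the square spanned by the grid. Their concatenation is then a \emph{link of level $k$} from $x$ to $x''$, with price
\[
D_{k-1}(x,x')+D_{k-1}(x',x'')-\eta l_k.
\]
A \emph{$k$-chain} is a concatenation of segments and links of levels at most $k$. Its price is the sum of their prices, and its \emph{junctions} are their endpoints.
\end{definition}

There are finitely many links, so optimal chains exist as long as the links have nonnegative price. The next lemma guarantees this. It is the only place where the bound on the competitive ratio is used.

\begin{lemma}[Discounts are small]\label{lem:real}
Let $\epsilon_0=10^{-4}$. For $k\le K$, every link of level $k$ has nonnegative price. Every optimal $k$-chain between points of $\Z^2$ has price at least $1-\epsilon_0$ times its length.
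\end{lemma}

\begin{proof}
We argue by induction on $k$. Call length minus price the \emph{discount}. By the inductive hypothesis, a link of level $j\le k$ has length at most $9l_j$ and discount at most $2\epsilon_0$ times its length. In particular its price is nonnegative. It consists of four \emph{quarters}, each of length at least $l_j/2$, whose ranks are not strictly monotone. So among three consecutive quarters, either the middle rank is weakly earliest (a \emph{valley}) or it is weakly latest (a \emph{peak}). Fix one such triple for each link.

Let $\gamma:[0,\Lambda]\to\R^2$ be the unit-speed curve of an optimal $k$-chain from $x$ to $x'$. We may assume that it contains a link. Let $\xi(t)$ be the coordinate of $\gamma(t)$ in the direction of $x'-x$. The price is at most $|x-x'|$, so
\[
\int_0^\Lambda(1-\xi')=\Lambda-|x-x'|\le2\epsilon_0\Lambda.
\]
Unfold the links recursively. They occupy parameter intervals that are nested or have disjoint interiors, and each link of level $j$ contributes $\eta l_j$ to the discount. Call a link \emph{crooked} if $1-\xi'$ has average above $1/100$ on some interval containing it, and \emph{straight} otherwise. By the maximal inequality, the crooked links cover length at most $400\epsilon_0\Lambda$. Together they contribute at most $800\epsilon_0^2\Lambda\le\epsilon_0\Lambda/2$.

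Suppose that $[t,t']$ contains a quarter of a straight link of level $j$. The union of $[t,t']$ and the link has length at most $19(t'-t)$, so
\begin{equation}\label{eq:gate}
\xi(t')-\xi(t)\ge0.8(t'-t)\ge0.4\,l_j.
\end{equation}
Let $S$ consist of the points $\pi(\gamma(t))$ with $\gamma(t)$ in the square spanned by the grid. Then $\tsp(S)\le C\Lambda$. Call $p\in S$ a \emph{$j$-leader} if it precedes every other point of $S$ within distance $l_j/3$.

Consider the straight links of level $j$. For each valley, the earliest point of the middle quarter is a $j$-leader, by \eqref{eq:gate} applied to the two adjacent quarters. For two consecutive peaks, take the earliest point of $S$ coming from the stretch between their middle quarters. It is no later than any point of those two quarters, so by \eqref{eq:gate} it is a $j$-leader. Again by \eqref{eq:gate}, different valleys give different leaders, and so do different pairs of peaks. Hence the number of straight links of level $j$ is at most one more than twice the number of $j$-leaders.

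Every $j$-leader, except the first point of $S$, is entered by a step of length at least $l_j/3$. Summing over $j$, the straight links contribute at most
\[
\eta\bigl(12\cost(S)+3\Lambda\bigr)\le C\eta\lambda\Lambda\le\epsilon_0\Lambda/2,
\]
provided $c_1$ is small.
\end{proof}

\subsection{The kernels}
For integers $t<t'$, put $T=t'-t$. Let $A_k^{t,t'}(a,z)$ be the least price of a $k$-chain from $(t,a)$ to $(t',z)$ with all its junctions in $[t,t']\times\R$. This function is $1$-Lipschitz in each variable, and $0\le A_k^{t,t'}\le T+|z-a|$. Let $\psi(\alpha)=32+\alpha^2/2$ for $|\alpha|\le8$, and $\psi(\alpha)=8|\alpha|$ otherwise. Define
\begin{equation}\label{eq:B}
B_k^{t,t'}(a,z)=\max\bigl\{A_k^{t,t'}(a,z)+6T,\ 2|z-a|\bigr\}+T\psi\Bigl(\frac{z-a}T\Bigr).
\end{equation}
The first entry attains the maximum for slopes in $[-3,3]$, and the second for slopes outside $(-7,7)$. So $B_k^{t,t'}$ is a kernel of width $T$. Also $B_k\le B_{k-1}$, and since $\psi$ is convex,
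\begin{equation}\label{eq:subadd}
B_k^{t,t''}(a,z)\le B_k^{t,t'}(a,b)+B_k^{t',t''}(b,z).
\end{equation}

\begin{lemma}\label{lem:kernel}
If $t'-t=r_k$, there is a Monge kernel $\widetilde B_k^{t,t'}$ of width $r_k$ with $B_k^{t,t'}\le\widetilde B_k^{t,t'}\le B_k^{t,t'}+2r_k/Z$.
\end{lemma}

\begin{proof}
Write $A=A_k^{t,t'}$. If $a\le a'$ and $z\le z'$, the polygons through the junctions of chains $a\to z'$ and $a'\to z$ intersect. Replace the two pieces that cross by straight segments, and exchange the tails. This shows that $A$ satisfies the Monge inequality up to an error $16l_k$.

Put $\kappa=r_k/Z$. Let $\widetilde A(a,z)$ be $\kappa$ plus the average of $A$ over $[a,a+\kappa]\times[z,z+\kappa]$. Then $A\le\widetilde A\le A+2\kappa$, and
\[
\partial_a\partial_z\widetilde A\le16l_k/\kappa^2\le1/r_k.
\]
Define $\widetilde B_k$ by \eqref{eq:B} with $\widetilde A$ in place of $A$. It is the maximum of $X=\widetilde A+6r_k+r_k\psi$ and $Y=2|z-a|+r_k\psi$. The function $Y$ is Monge, and $X$ is Monge for slopes in $(-8,8)$.

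It suffices to check the Monge inequality on small rectangles. The maximum is $X$ for slopes in $[-3,3]$, and $Y$ for slopes outside $(-7.5,7.5)$. For slopes in $(2,8)$, the difference $Y-X$ increases in $z$ and decreases in $a$. Hence
\[
Y(a,z)+X(a',z')\le(Y-X)(a,z')+X(a,z')+X(a',z)=Y(a,z')+X(a',z).
\]
The other mixed case and the negative slopes are handled in the same way.
\end{proof}

\begin{lemma}[Savings]\label{lem:saving}
Let $k\ge1$, let $(t,b)\in R\cap\Z^2$, and write $l=l_k$. For $a=b-\alpha l$ and $z=b+\alpha'l$, put
\[
\Delta=B_{k-1}^{t-l,t}(a,b)+B_{k-1}^{t,t+l}(b,z)-B_k^{t-l,t+l}(a,z).
\]
\begin{enumerate}[label=(\roman*)]
\item If $|\alpha|,|\alpha'|\le8$, then $\Delta\ge l(\alpha-\alpha')^2/4$.
\item If $|\alpha|,|\alpha'|\le3$ and the two legs do not have the same nonzero color, then $\Delta\ge\eta l/2$.
\end{enumerate}
Here the legs are $(t-l,\lfloor a\rfloor)\to(t,b)$ and $(t,b)\to(t+l,\lfloor z\rfloor)$, with colors given by $\chi_k$.
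\end{lemma}

\begin{proof}
The maximum in \eqref{eq:B} is subadditive, and the term $\psi$ gives (i). In case (ii), all three maxima are attained by their first entries. The legs form a link, which saves $\eta l$, and rounding costs at most $4$.
\end{proof}

We call $x\in\Z^2$ \emph{$k$-split} unless the three colors $\chi_k(x,x+l_k(1,\nu))$, $\nu\in\{-1,0,1\}$, are equal and nonzero. This notion and the kernels single out the direction of time. They can be defined in the same way for the other three coordinate directions, using the same links and colors.

\section{Decay of the potential}\label{sec:potential}

Let $\epsilon$ be a small absolute constant, to be fixed in Lemma \ref{lem:pivot}. Put
\begin{equation}\label{eq:param}
\beta=\sqrt{\epsilon\eta},\qquad \delta=\frac{\beta}{500\sqrt L},\qquad \tau=\frac{\beta^2\delta}{24L}.
\end{equation}
Then $10\delta^3/\tau\le10^{-3}$. Also $\tau$ is an absolute constant times $c_*^{-3/2}L/m$, so $\tau\ge1/m$ for large $N$. The \emph{penalty} of a class of mass $\rho$ is
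\[
\phi(\rho)=\tau\bigl(1+\log(1+\rho/\tau^2)\bigr).
\]
This function is concave. For masses in $[0,20]$ it satisfies
\[
\tau\le\phi\le3\tau L,\qquad \phi'\le m,\qquad \phi(\rho)+\phi(\rho')-\phi(\rho+\rho')\ge\tau.
\]

A \emph{$k$-cell} is a rectangle $Q=[t,t+r_k]\times I$ of the tiling by $r_k\times h_k$ rectangles with corners in $r_k\Z\times h_k\Z$. A pair of fans $u\le v$ on $I$ is \emph{admissible} for $Q$ if
\[
v_j(z)-u_j(a)\le\widetilde B_k^{t,t+r_k}(a,z)\qquad\text{for all $j$ and all }a,z\in I.
\]
Define
\[
\val(u,v)=\frac{\A_I(u,v)}{|Q|}-\sum_j\phi(\text{mass of the $j$th class of }v),
\qquad \Psi_k(Q)=\sup\val(u,v),
\]
where the supremum is over admissible pairs, with $n$ arbitrary. Since $v-u\le40r_k$, and since the pair with $n=1$ is admissible, we have $-1\le\Psi_k\le1600$.

\begin{proposition}\label{prop:main}
Let $1\le k\le K$, and let $Q\subset R$ be a $k$-cell. Let $\sigma(Q)$ be the fraction of the points of $r_{k-1}\Z^2\cap Q$ that are $k$-split. Then
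\[
\Psi_k(Q)\le\avg_{q\subset Q}\Psi_{k-1}(q)-c\tau\sigma(Q)+O(m^{-8}),
\]
where the average is over the $(k-1)$-cells in $Q$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose a point is $k$-split in none of the four directions. Then its eight outgoing colors, towards $x+l_k\{-1,0,1\}^2$, are equal and nonzero. By antisymmetry of $\chi_k$, this cannot happen at all three of the points $x$, $x+l_k(1,0)$ and $x+l_k(1,1)$. So the fractions of split points in $r_{k-1}\Z^2\cap R$, added over the four directions, total at least $1/4$.

Let $P_k$ be the sum over the four directions of the average of $\Psi_k$ over the $k$-cells in $R$. Proposition \ref{prop:main} gives $P_k\le P_{k-1}-c\tau$. As $|P_k|\le C$, we get $K\tau\le C$. But $K\tau\ge c\,c_*^{-3/2}$, which is a contradiction for small $c_*$.
\end{proof}

The rest of this section proves Proposition \ref{prop:main}.

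\subsection{Evolving a fan}
Fix $k$ and $Q=[t_*,t_*+r_k]\times I$. Write
\[
r=r_{k-1},\qquad h=h_{k-1}=Zr,\qquad \ell=Zh,\qquad l=l_k=Z\ell.
\]
The letter $q$ always denotes a $(k-1)$-cell in $Q$, and $I_q$ its range of heights.

Fix an admissible pair $(u,v)$ for $Q$ with value at least $-2$, so that $n\le Cm$. Let $\rho_1,\dots,\rho_n$ be the masses of $u$. Extend each $u_j$ to $\R$ linearly, with its mean slope on $I$. Put $F(t_*,\cdot)=u$ and
\[
F_j(t,z)=\min_a\{u_j(a)+B_k^{t_*,t}(a,z)\}\ge u_j(z).
\]
We construct fans $f(t,\cdot)\ge F(t,\cdot)$ for $t\in r\Z$, starting from $f(t_*,\cdot)=u$. There are two moves.
\begin{itemize}
\item An \emph{advance} sets $f(t+r,\cdot)=\T f(t,\cdot)$, with the kernel $\widetilde B_{k-1}^{t,t+r}$. It preserves $f\ge F$, by \eqref{eq:subadd}.
\item A \emph{dent} replaces $f(t,\cdot)$ by a smaller fan $f'$ that still satisfies $f'\ge F(t,\cdot)$. Its \emph{area} is $\A_I(f',f(t,\cdot))\ge0$.
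\end{itemize}
We will make at most $r_k/l$ dents, each lowering the fan by at most $l$. From now on we write $g_j=f_j-f_{j-1}$.

The advance across a cell $q$ restricts to an admissible pair for $q$, which we call \emph{inherited}. Let $\rho_j(q)$ be the masses of its right-hand fan. Define
\begin{gather*}
\Phi_j(q)=\phi(\rho_j)+\phi'(\rho_j)(\rho_j(q)-\rho_j)-\phi(\rho_j(q))\ge0,\\
G(q)=\Psi_{k-1}(q)-\val(\text{inherited pair})+\sum_j\Phi_j(q)\ge0.
\end{gather*}

\begin{lemma}[Budget]\label{lem:budget}
Let $\mathcal D$ be the total area of the dents. Then
\[
\avg_q\Psi_{k-1}(q)\ge\val(u,v)+\avg_qG(q)+\mathcal D/|Q|-O(m^{-8}).
\]
\end{lemma}

\begin{proof}
Let $f^*$ be the final fan. Throughout the evolution $\|f-u\|\le40r_k$, and the sizes of the moves sum to $O(r_k)$. By Lemma \ref{lem:area}(ii), the areas of the inherited pairs sum to $\A_I(u,f^*)+\mathcal D+O(nr_k^2)$.

At distance more than $8r_k$ from the ends of $I$, the minimum defining $F$ is attained in $I$. Admissibility then gives $f^*\ge v-2r_k/Z$ there, and elsewhere $f^*\ge v-Cr_k$. By \eqref{eq:area} and Lemma \ref{lem:area}(ii),
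\[
\A_I(u,f^*)\ge\A_I(u,v)-O(n|Q|/Z).
\]
Finally, the masses on $I$ of $v$ and of every $f(t,\cdot)$ are $\rho_j+O(1/Z)$. Hence the average over $q$ of $\sum_j[\phi(\rho_j(q))+\Phi_j(q)]$ equals the penalty of $(u,v)$, up to $O(nm/Z)$.
\end{proof}

It remains to prove the following.

\begin{lemma}[One window]\label{lem:window}
Suppose the evolution has reached a time $t\in l\Z$, with $t+4l\le t_*+r_k$. Let $\sigma$ be the fraction of $k$-split points in $r\Z^2\cap((t+l,t+2l]\times I)$. The evolution can be continued to time $t+4l$ with at most one dent, of area $\mathcal D$, so that
\[
\avg_{q\subset[t,t+4l]\times I}G(q)+\frac{\mathcal D}{l|I|}\ge c\tau\sigma-O(m^{-8}).
\]
\end{lemma}

Indeed, there are four ways to cut $Q$ into such windows, up to leftover strips of total width $O(l)$. One of them captures a quarter of the split points outside those strips. Lemmas \ref{lem:budget} and \ref{lem:window} then give Proposition \ref{prop:main}.

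For the rest of the section we fix a window. We let $f$ and $G$ refer to the evolution across it without dents.

\subsection{Walls in the small cells}
For almost every value $\theta$, the equation $g_j(t,y)=\theta$ has at most one solution $y$ at each time. We call the resulting sequence of heights a \emph{wall} of class $j$. By \eqref{eq:speed}, a wall moves by at most $8r$ in each advance. Along a wall, the slacks of $f_{j-1}$ and $f_j$ agree. The \emph{walls of $q$} are those that end in $I_q$ after the advance across $q$. They have $d\theta$-measure $\rho_j(q)h$. Integrating over the class-$j$ walls of $q$, define
\begin{align*}
\Xi_j(q)&=\frac1{rh}\int(\text{slack of $f_j$ during the advance})\,d\theta,\\
\omega_j(q)&=\frac1{rh}\int(\text{decrease of $g_{j+1}$ during the advance})\,d\theta\qquad(j<n).
\end{align*}

Let $X=(X^-,X^+)$ be a pair of $20$-Lipschitz functions with $\|X^+-X^-\|=O(r)$. View $g_j$ as the pair $(g_j^-,g_j^+)$ on the two sides of $q$. Then, with the form taken over $I_q$,
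\begin{equation}\label{eq:wall}
\int(\text{increase of $X$ along the wall})\,d\theta=[X,g_j]+O(r^2).
\end{equation}
To see this, note that the left side equals
\[
\int_{I_q}X^+dg_j^+-\int_{I_q}X^-dg_j^--\bigl[X^-(g_j^+-g_j^-)\bigr]_{\partial I_q}+O(r^2),
\]
and integrate by parts. In particular, $\omega_j(q)=[g_j,g_{j+1}]/(rh)+O(1/Z)$.

\begin{lemma}\label{lem:tests}
For every cell $q$ in the window,
\[
\sum_j(\Xi_j(q)-12\tau L)_++\sum_{j<n}(\tau-\omega_j(q))_+\le CG(q)+O(m^{-8}).
\]
\end{lemma}

\begin{proof}
We compare the inherited pair $(f^-,f^+)$ with other admissible pairs. Deleting the vertex $j$ loses area $[g_j,g_{j+1}]$ and saves at least $\tau$ in penalty. These changes add over nonadjacent vertices. Treating even and odd $j$ separately bounds the second sum.

For the first sum, put
\[
o_j=\tfrac12(f^-_{j-1}+f^-_j)-\T^*\bigl(\tfrac12(f^+_{j-1}+f^+_j)\bigr).
\]
Thus $o_j(a')$ is the minimum over $z'$ of $\frac12(s_{j-1}+s_j)(a',z')$, where $s_p$ is the slack of the vertex $p$. Also $0\le o_j\le40r$.

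We claim that a wall from $a'$ to $z$ has slack at most $2o_j(a')$. Let $z'$ attain the minimum, and suppose that $z'\ge z$. Let $a$ attain $\T f^-_{j-1}(z)$. Lemma \ref{lem:monge}(ii) gives $a\ge a'$. Lemma \ref{lem:monge}(iii) then gives $s_{j-1}(a',z)\le s_{j-1}(a',z')\le2o_j(a')$. If $z'\le z$, use $f_j$ instead. This proves the claim, and hence
\[
\Xi_j(q)\le\frac2{rh}\int_{I_q}o_j\,dg_j^-+O(1/Z).
\]
Now choose any set of classes and insert their midpoints into $f^\pm$. Then replace the left fan by $\T^*$ of the right fan. The resulting pair is admissible. By Lemma \ref{lem:area}, its area is larger by at least $\frac12\sum\int_{I_q}o_j\,dg_j^--O(nr^2)$, where the sum is over the chosen classes. The penalty grows by at most $3\tau L$ per chosen class. Choosing the classes with $\Xi_j(q)>12\tau L$ completes the proof.
\end{proof}

Suppose that some $\rho_j$ is less than $100\tau^2$. By \eqref{eq:wall}, deleting a vertex between class $j$ and a neighbor loses area at most $C\rho_j(q)rh+O(r^2)$. So $G(q)\ge\tau-C\rho_j(q)-O(1/Z)$. Then $G$ has average at least $\tau/2$, and Lemma \ref{lem:window} holds without a dent. \emph{We may therefore assume that $\rho_j\ge100\tau^2$ for all $j$.}

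Let $d_j(q)=|\rho_j(q)/\rho_j-1|$ when this exceeds $1/5$, and $d_j(q)=0$ otherwise. We have $\Phi_j(q)=\tau(x-1-\log x)$ with $x=(\rho_j(q)+\tau^2)/(\rho_j+\tau^2)$. Hence
\begin{equation}\label{eq:d}
\sum_jd_j(q)\le CG(q)/\tau.
\end{equation}
We call the class $j$ \emph{heavy} if $\rho_j\ge\delta$, and \emph{light} otherwise. For a heavy class, $\beta^2\rho_j\ge24\tau L$.

\subsection{Good blocks}
Let $t$ be the start of the window. Fix $t_1\in r\Z\cap(t+l,t+2l]$, and put $t_\mu=t_1+(\mu-1)l$ for $\mu=0,1,2,3$. Between two of these times, let $\BB$ be the product of the kernels used in the advances. It is Monge, and $\BB\ge B_{k-1}\ge B_k$. Let $s_p(a,z)$ be the slack of the vertex $p$ for $\BB$. The times will be clear from the context. Define the \emph{reserve}
\[
w_p(z)=f_p(t_2,z)-\min_a\{f_p(t_0,a)+B_k^{t_0,t_2}(a,z)\}\ge0.
\]
It measures how much $f_p$ could be lowered using the links of level $k$. Note that $w_n=0$.

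For each $j$, cut the line of values of $g_j$ into half-open intervals of length $\rho_j\ell$, called the \emph{blocks} of class $j$. We consider only blocks that $g_j(t_1,\cdot)$ meets at a point of $I$ at distance at least $500l$ from its ends. By \eqref{eq:speed}, this keeps the points, intervals and cells below within the heights $I$.

\begin{definition}\label{def:good}
A block $\Sigma$ of class $j$ is \emph{good} if the following hold whenever $x_0,\dots,x_3\in I$ satisfy $g_j(t_\mu,x_\mu)\in\Sigma$. Conditions involving $g_{n+1}$ are omitted.
\begin{enumerate}[label=(\alph*)]
\item Let $i\in\{j,j+1\}$, and let $J\subset I$ be an interval containing $x_\mu$ with $|J|\ge\ell$. Then the increase of $g_i(t_\mu,\cdot)$ over $J$ lies in $[\rho_i|J|/2,\,2\rho_i|J|]$.
\item $g_{j+1}(t_\mu,x_\mu)-g_{j+1}(t_{\mu+1},x_{\mu+1})\ge\tau l/(5\rho_j)$ for $\mu=0,1,2$.
\item If $j$ is heavy, then $s_p(x_\mu,x_{\mu+1})\le4\beta^2l$ for $p\in\{j-1,j\}$ and $\mu=0,1,2$.
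\item If $j$ is heavy, then $w_j(x_2)\le6\beta^2l$.
\end{enumerate}
\end{definition}

Let $\bar G(t')$ be the average of $G$ over the column of cells ending at time $t'$, and put
\[
\Gamma=m^{-8}+\sum_{\mu=0}^3\bar G(t_\mu)+\frac rl\sum_{t_0<t'\le t_3}\bar G(t').
\]
At time $t_\mu$, regard $d_j$ as a step function of the height, using the column ending at $t_\mu$. Put $d_{n+1}=0$. Let $U_{j,\mu}$ be the union of all intervals $J\subset I$ with $|J|\ge\ell$ on which $d_j+d_{j+1}$ has average above $1/10$.

\begin{lemma}\label{lem:blocks}
Let $\mathsf N_1$ be the number of blocks, of all classes, that violate one of (a)--(c). Then
\[
\ell\,\mathsf N_1+\sum_{j,\mu}|U_{j,\mu}|\le C\Gamma|I|/\tau.
\]
\end{lemma}

\begin{proof}
The maximal inequality and \eqref{eq:d} bound the measure of the sets $U_{j,\mu}$. Condition (a) holds at every $x_\mu\notin U_{j,\mu}$, because $h$ is much smaller than $\rho_i\ell$. Over a component $J$ of $U_{j,\mu}$, the function $g_j$ increases by at most $\rho_j(1.2|J|+\int_Jd_j)+40h$. So it meets at most $C(|J|+\int_Jd_j)/\ell$ blocks there. This bounds the number of blocks violating (a).

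Now let $\Sigma$ satisfy (a). At each time $t_\mu$, its preimage under $g_j$ has length at most $2\ell$. The quantities in (b) and (c) are $20$-Lipschitz in each endpoint, and $\ell$ is much smaller than $\tau l$ and $\beta^2l$. On each interval $[t_\mu,t_{\mu+1}]$, it therefore suffices to find two walls in $\Sigma$. Along the first, $g_{j+1}$ should decrease by at least $\tau l/(4\rho_j)$. If $j$ is heavy, the slacks of the advances along the second should sum to at most $3\beta^2l$.

Put
\begin{align*}
e_j(q)&=\Bigl(\frac{\tau\rho_j(q)}{2\rho_j}-\omega_j(q)\Bigr)_+\le(\tau-\omega_j(q))_++\tau d_j(q),\\
e'_j(q)&=\bigl(\Xi_j(q)-\beta^2\rho_j(q)\bigr)_+\le(\Xi_j(q)-12\tau L)_++24\tau L\,d_j(q),
\end{align*}
the second only for heavy $j$. By Lemma \ref{lem:tests} and \eqref{eq:d},
\begin{equation}\label{eq:excess}
\sum_j\bigl(e_j(q)+e_j'(q)/L\bigr)\le CG(q)+O(m^{-8}).
\end{equation}
In each advance, $\Sigma$ consists of all the walls of certain cells, together with a remainder of measure at most $40h$. Let $E$ and $E'$ be $rh$ times the sums of $e_j$ and $e_j'$ over these cells, during $[t_\mu,t_{\mu+1}]$. Integrating over $\Sigma$ gives
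\begin{align*}
\int_\Sigma(\text{total decrease of }g_{j+1})\,d\theta&\ge\tau l\ell/2-E-O(mlh),\\
\int_\Sigma(\text{total slack})\,d\theta&\le\beta^2l\rho_j\ell+E'+O(lh).
\end{align*}
So the two walls exist unless $E>\tau l\ell/8$ or $E'>24\tau Ll\ell$. Each cell is counted for at most one block of each class. Summing \eqref{eq:excess} finishes the proof.
\end{proof}

\subsection{Making a dent}
The next lemma turns large reserves into a loss of area.

\begin{lemma}\label{lem:dent}
Let $\mathsf N_2$ be the number of blocks that satisfy (a)--(c) but violate (d). There is a dent at time $t_3$, lowering the fan by at most $l$, whose area is at least $c\tau l\ell\,\mathsf N_2$.
\end{lemma}

\begin{proof}
Consider one such block. Its class $j$ is heavy, and $j<n$. Choose $x_2$ with value in the block and $w_j(x_2)>6\beta^2l$. By \eqref{eq:speed} there is $x_3$ with $|x_3-x_2|\le8l$ and $g_j(t_3,x_3)=g_j(t_2,x_2)$. Functions written without a time are evaluated at $t_3$.

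Put $W=\tau l/(5\rho_j)\le\beta^2l$. By (b), $g_{j+1}(t_2,x_2)\ge g_{j+1}(x_3)+W$. Let $x'>x_3$ be the first point with $g_{j+1}(x')=g_{j+1}(x_3)+W$, and put $J=[x_3,x']$. The Lipschitz bound and \eqref{eq:speed} give $100\ell\le W/20\le|J|\le16l$.

Take $x\in[x_3,x')$, and let $a$ be a height at time $t_2$ with $s_{j+1}(a,x)=0$. By Lemma \ref{lem:monge}(ii),
\[
g_{j+1}(t_2,a)\le g_{j+1}(x)<g_{j+1}(t_2,x_2),
\]
so $a<x_2$. Lemma \ref{lem:monge}(iii) gives $s_{j+1}(x_2,x)\le s_{j+1}(x_2,x_3)$. Equivalently,
\[
s_j(x_2,x)\le s_j(x_2,x_3)+g_{j+1}(x)-g_{j+1}(x_3)\le5\beta^2l.
\]
By \eqref{eq:subadd} and $f\ge F$, it follows that on $J$
\begin{equation}\label{eq:room}
F_j(t_3,x)\le f_j(t_2,x_2)-w_j(x_2)+\BB(x_2,x)\le f_j(x)-W.
\end{equation}

Define
\[
\varphi_J(x)=\min\{g_j(x)-g_j(x_3),\ g_{j+1}(x')-g_{j+1}(x)\}\quad\text{on }J,
\]
and $\varphi_J=0$ elsewhere. Then $0\le\varphi_J\le W$ and $-dg_{j+1}\le d\varphi_J\le dg_j$. We apply (a) at $x_3$. It gives $\rho_{j+1}|J|/2\le W\le2\rho_{j+1}|J|$. On the subinterval $x_3+[|J|/100,|J|/8]$, it gives $\varphi_J\ge c|J|\min(\rho_j,\rho_{j+1})$. It also shows that $g_j+g_{j+1}$ increases by at least $c|J|(\rho_j+\rho_{j+1})$ over this subinterval. Therefore
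\begin{equation}\label{eq:onedent}
\int\varphi_J\,d(g_j+g_{j+1})\ge c\rho_j\rho_{j+1}|J|^2\ge c\tau l|J|.
\end{equation}

For each $j$, choose a disjoint subfamily of these intervals whose threefold dilates cover all of them. By (a), $g_j$ meets at most $8|J|/\ell$ blocks on the dilate of $J$. So the chosen intervals, over all $j$, have total length at least $\ell\,\mathsf N_2/8$.

Let $\varphi_j$ be half the sum of the chosen $\varphi_J$ of class $j$, and put $\varphi_0=\varphi_n=0$. Then $dg_j-d\varphi_j+d\varphi_{j-1}\ge0$, so $f-\varphi$ is a fan. By \eqref{eq:room} it dominates $F$. Lemma \ref{lem:area}(i) and \eqref{eq:onedent} bound the area of this dent from below.
\end{proof}

\subsection{Good points are not split}

\begin{lemma}\label{lem:pivot}
Let $b\in r\Z\cap I$ be at distance at least $1000l$ from the ends of $I$. Suppose that for every $j$ the values $g_j(t_1,b)$ and $g_j(t_2,b+\nu l)$, $\nu\in\{-1,0,1\}$, lie in good blocks. Then $(t_1,b)$ is not $k$-split.
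\end{lemma}

\begin{proof}
By \eqref{eq:speed}, there are $a_j,z_j$ within $8l$ of $b$ such that
\[
g_j(t_0,a_j)=g_j(t_1,b)=g_j(t_2,z_j).
\]
Put $\alpha_j=(b-a_j)/l$ and $\alpha_j'=(z_j-b)/l$. By (b), both $a_j-a_{j+1}$ and $z_{j+1}-z_j$ exceed $\ell$. Then (a) and (b) give
\begin{equation}\label{eq:spread}
\alpha_{j+1}-\alpha_j,\ \ \alpha'_{j+1}-\alpha'_j\ \ge\ \frac{\tau}{10\rho_j\rho_{j+1}}.
\end{equation}
Changing the vertex from $p-1$ to $p$ changes the slack on $(b,z_j)$ by $g_p(t_2,z_p)-g_p(t_2,z_j)$. The same holds on the incoming side. So by (a),
\begin{equation}\label{eq:switch}
|(s_p-s_{p-1})(b,z_j)|\le2\rho_pl|\alpha'_j-\alpha'_p|,\qquad
|(s_p-s_{p-1})(a_j,b)|\le2\rho_pl|\alpha_j-\alpha_p|.
\end{equation}
Finally, let $\Delta(a,z)$ be the saving of Lemma \ref{lem:saving} at $(t_1,b)$. The definitions of slack and reserve give, for every vertex $p$,
\begin{equation}\label{eq:key}
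\Delta(a,z)\le s_p(a,b)+s_p(b,z)+w_p(z).
\end{equation}

\emph{Step 1: the heavy classes reach beyond the slopes $\pm2$.} Consider a run of consecutive light classes, over which $\alpha_p$ increases by at most $\Theta$. By \eqref{eq:spread} and \eqref{eq:param}, its total mass is at most
\begin{equation}\label{eq:run}
\delta+10\delta^3\Theta/\tau\le\beta+\Theta/1000.
\end{equation}
Since $\Theta\le16$, this is less than $1/50$. In particular, heavy classes exist. Let $j$ be the last one. By (c) and \eqref{eq:switch}, $s_n(b,z_j)\le l$. On the other hand $f_n(t,y)=10y$, so \eqref{eq:B} gives
\[
s_n(b,z_j)\ge l\bigl(38+\tfrac12(\alpha_j')^2-10\alpha_j'\bigr).
\]
The right side is at least $20l$ when $\alpha_j'\le2$. Hence $\alpha_j'>2$. Symmetrically, the first heavy class has outgoing slope less than $-2$.

\emph{Step 2: consecutive heavy classes are close.} For a heavy class $j$, apply \eqref{eq:key} to $(a_j,z_j)$ with $p=j$. Conditions (c) and (d) give $\Delta(a_j,z_j)\le14\beta^2l$. By Lemma \ref{lem:saving}(i), $|\alpha_j-\alpha_j'|\le8\beta$.

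Let $i<j$ be consecutive heavy classes, and put $\Theta=\alpha_j-\alpha_i$. By (c), \eqref{eq:switch} and \eqref{eq:run},
\[
s_i(a_j,b)\le4\beta^2l+2(\beta+\Theta/1000)\Theta l.
\]
Apply \eqref{eq:key} to $(a_j,z_i)$ with $p=i$. Lemma \ref{lem:saving}(i) yields
\[
\tfrac14(\Theta-8\beta)_+^2\le14\beta^2+2\beta\Theta+\Theta^2/500.
\]
So $\Theta\le C\beta$, and hence $\alpha_j'-\alpha_i'\le C\beta$. Using \eqref{eq:switch} once more,
\begin{equation}\label{eq:tight}
s_i(a_i,b),\ \ s_i(a_j,b),\ \ s_i(b,z_i),\ \ s_i(b,z_j)\ \le\ C\beta^2l.
\end{equation}

\emph{Step 3: the colors agree.} Each of the pairs $(a_i,z_i)$, $(a_j,z_i)$ and $(a_j,z_j)$ now has $\Delta\le C\beta^2l=C\epsilon\eta l$. The constants do not depend on $\epsilon$. We fix $\epsilon$ so that this bound, and the one at the end of this proof, are less than $\eta l/2$.

Consider the heavy classes with $|\alpha_j'|\le2$. By Lemma \ref{lem:saving}(ii), all their incoming and outgoing legs have one common nonzero color.

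Let $z=b+\nu l$ with $\nu\in\{-1,0,1\}$. By Steps 1 and 2, there are consecutive classes $i<j$ among these with $z_i\le z\le z_j$. Choose $a$ at time $t_1$ with $s_i(a,z)=0$. Apply Lemma \ref{lem:monge}(iii), comparing with $z_i$ if $a\le b$ and with $z_j$ otherwise. Together with \eqref{eq:tight}, it gives $s_i(b,z)\le C\beta^2l$. Also $w_i(z)\le6\beta^2l$, because $g_i(t_2,z)$ lies in a good block. So \eqref{eq:key} gives $\Delta(a_i,z)\le C\beta^2l$. By Lemma \ref{lem:saving}(ii), the leg from $(t_1,b)$ to $(t_2,z)$ has the common color.
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Lemma \ref{lem:window}]
At time $t_1$ or $t_2$, the preimage in $I$ of a block of class $j$ is an interval. If it is longer than $2\ell$, it lies in the corresponding set $U_{j,\mu}$. So the preimages of all blocks that are not good contain at most
\[
\frac Cr\Bigl(\ell\,\mathsf N_1+\ell\,\mathsf N_2+\sum_{j,\mu}|U_{j,\mu}|\Bigr)
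\]
points of $r\Z$. Let $\mathcal D(t_1)$ be the area of the dent from Lemma \ref{lem:dent}. By Lemmas \ref{lem:blocks}--\ref{lem:pivot}, the fraction of split points at time $t_1$ is at most
\[
\frac C\tau\Bigl(\Gamma+\frac{\mathcal D(t_1)}{l|I|}\Bigr)+\frac{Cl}{|I|}.
\]
Averaging over $t_1$ gives
\[
c\tau\sigma\le\avg_qG(q)+\max_{t_1}\frac{\mathcal D(t_1)}{l|I|}+O(m^{-8}).
\]
If the first term is the larger, cross the window without a dent. Otherwise make the best dent and then advance to the end of the window. The new values of $G$ are again nonnegative, so the lemma holds in both cases.
\end{proof}

This completes the proof of Proposition \ref{prop:main}, and with it that of Theorem \ref{thm:lower}.

\section{An order with rotating strips}\label{sec:upper}

We now prove Theorem \ref{thm:upper}. The order is a hierarchy of thin strips, as in \cite{CS}, but their direction turns slowly with the scale. We use the following theorem of Jones \cite{Jon}. Let $\gamma$ be a planar curve of length $\Lambda$. For a dyadic square $Q$ of side $\ell(Q)$, let $b(Q)\ell(Q)$ be the least width of a strip containing $\gamma\cap3Q$. Then
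\begin{equation}\label{eq:jones}
\sum_Qb(Q)^2\ell(Q)\le C\Lambda.
\end{equation}

\subsection{The order}
Put $M=\lceil m^{1/3}\rceil$ and $e_j=(\cos\frac{\pi j}M,\sin\frac{\pi j}M)$ for $j\ge0$. The \emph{lines of level $j$} are those on which $2^j\langle x,e_j\rangle$ is an integer. Place the grid in the unit square with spacing $1/(2N)$, avoiding all these lines. Order its points lexicographically by the sequence $(\lfloor2^j\langle p,e_j\rangle\rfloor)_{j\ge0}$.

The lines of levels at most $j$ cut the square into convex \emph{$j$-pieces}, and the whole square is the only $(-1)$-piece. Each piece is an interval of the order. A $j$-piece has diameter $O(M2^{-j})$ and width $O(2^{-j})$ in the direction $e_{j+1}$. So it contains $O(1)$ pieces of the next level. The \emph{level} of a step is the first level that separates its endpoints. A step of level $j$ has length $O(M2^{-j})$, so all levels are $O(m)$.

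The lines of levels at most $j$ form at most $M$ parallel families, with spacings $2^{-j},2\cdot2^{-j},4\cdot2^{-j},\dots$. A disc of radius $O(M2^{-j})$ therefore meets $O(M)$ of them, and $O(M^2)$ $j$-pieces. At most one step leaves each piece. Hence
\begin{equation}\label{eq:count}
\text{only $O(M^2)$ steps of level at most $j$ start in such a disc.}
\end{equation}

\begin{lemma}\label{lem:cone}
Fix a point $x$, a unit vector $v$ and $\vartheta\in[2/M,1/100]$. Consider steps that join the two opposite cones with apex $x$, axis $v$ and half-angle $\vartheta$. The number of such steps with levels among $n$ given consecutive integers is $O\bigl((M\vartheta)^2(1+n/M)\bigr)$.
\end{lemma}

\begin{proof}
Call the cones left and right. Call a level \emph{transversal} if its lines make an angle greater than $\vartheta$ with $v$. When such a level first separates a left point from a right point, it orders them according to the sign of $\langle v,e_j\rangle$. This sign is constant along a run of consecutive transversal levels. Divide the $n$ levels into such runs and single non-transversal levels. There are $O(M\vartheta(1+n/M))$ groups, so it suffices to show that each has $O(M\vartheta)$ steps.

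Let a group start at level $j$. Each of its steps lies in a $(j-1)$-piece. We claim that each piece contains $O(1)$ of them. This is clear for a single level. For a run, suppose that left precedes right, and let $(p_i,q_i)$, $i=1,2,3$, be three steps in one piece, listed in order. The right point $q_1$ precedes the left point $p_3$, so the run does not separate them. Then it cannot separate $p_2$ from $q_2$, a contradiction.

The steps of the group cross the perpendicular to $v$ at $x$ within distance $O(\vartheta M2^{-j})$ of $x$. List the pieces containing them in their order along this segment. Two successive pieces are separated by a line of level less than $j$. This line has both left and right points on each side, so it is not transversal. Different successive pairs give different lines. The non-transversal lines form $O(M\vartheta)$ families, with distinct dyadic spacings of at least $2^{-j}$. So $O(M\vartheta)$ of them meet the segment.
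\end{proof}

\subsection{Bounding the cost}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\gamma$ be a closed unit-speed polygon through $S$ of length $\Lambda\le2\tsp(S)$. We show that $\cost(S)=O((M^2+m/M)\Lambda)$.

\emph{Step 1: short steps.} By \eqref{eq:count}, the levels with $2^{-j}\ge\Lambda$ have $O(M^2)$ steps in total, and these cost $O(M^2\Lambda)$. Every other level has $O(M^22^j\Lambda)$ steps. Those of length at most $M^{-3}2^{-j}$ cost $O(m\Lambda/M)$ in total.

A remaining step has length in $[r,2r)$ for some dyadic $r$, and level $\log_2(1/r)+O(\log M)$. Assign it to the dyadic square $Q$ of side $r/16$ in which it starts. Let $B_Q$ be the concentric disc of radius $10r$. Let $b_Q$ be the least number such that $\gamma\cap B_Q$ lies within $b_Qr$ of some line $L_Q$. Applying \eqref{eq:jones} to ancestors of $Q$ gives $\sum_Qb_Q^2r=O(\Lambda)$.

\emph{Step 2: squares that are not flat.} Each square carries $O((1+Mb_Q)^2)$ steps. For $b_Q\ge c$, this is \eqref{eq:count}. Otherwise apply Lemma \ref{lem:cone} with $\vartheta=C(b_Q+1/M)$, at two points of $L_Q$ at distance about $r/2$ from $Q$. So the squares with $b_Q\ge1/M$ cost $O(M^2\Lambda)$. The others carry $O(1)$ steps each. We may also discard the $O(1)$ of these with $r\ge r_0/100$, where $r_0$ is the diameter of $S$.

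\emph{Step 3: dead ends.} For a remaining step $(p,q)$, let $\zeta$ be the coordinate along $L_Q$ with $\zeta(p)=0<\zeta(q)$. Suppose that no point of $\gamma\cap B_Q$ has $\zeta=r/2$. Followed from $p$ in either direction, $\gamma$ then stays in $\{\zeta<r/2\}$ until it leaves $B_Q$, where $\zeta\le-9r$.

Let $e$ be a coordinate direction within $45^\circ$ of the direction of $\zeta$. For $a\in\langle p,e\rangle-(r,2r)$, consider the component of $\{\langle\gamma,e\rangle>a\}$ that contains $p$. It stays in $B_Q$ and rises above $a$ by an amount in $[r,3r]$. So $e$, $a$ and the component determine $Q$ up to $O(1)$ choices. For each $e$, the number of proper components has integral at most $\Lambda$ over $a$. These steps therefore cost $O(\Lambda)$.

\emph{Step 4: a corona decomposition.} The construction here is in the spirit of \cite{DS}. Cut $\gamma$ at two points of $S$ at distance $r_0$, obtaining the two arcs of generation $0$. For generation $k$, cut each arc of generation $k-1$ into as many arcs as possible with chords of length at least $2^{-k}r_0$. By maximality, every point of such an arc is within $2^{-k}r_0$ of one of its ends. So its diameter is at most $4\cdot2^{-k}r_0$.

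Assign each step that is still left to an arc containing a point of $B_Q$ with $\zeta=r/2$. We take the generation with $2^{-k}r_0\in(r/200,r/100]$. The chord of this arc makes an angle $O(1/M)$ with $L_Q$. Only generations up to some $k_*=O(m)$ are used.

Group the arcs of these generations into trees, with the two initial arcs as roots. An arc joins the tree of its parent if its oriented chord makes an angle at most $1/M$ with that of the root. Otherwise it is a \emph{stopping arc} of that tree, and becomes a new root. The arcs of generation $k_*+1$ are also stopping arcs, of the trees of their parents. Thus the stopping arcs of a tree partition its root.

Write $\operatorname{ch}$ for chord length. Projecting onto the chord of the root, we get for each tree
\[
\sum_{\text{stopping arcs}}\operatorname{ch}-\operatorname{ch}(\text{root})\ge\bigl(1-\cos\tfrac1M\bigr)\sum_{\text{new roots}}\operatorname{ch}.
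\]
Summed over the trees, the left side telescopes to at most $\Lambda$. So the chords of all stopping arcs have total length $O(M^2\Lambda)$.

For a tree $\mathcal T$, define $\omega_{\mathcal T}\le1$ on each stopping arc to be its chord divided by its length. The integral of $\omega_{\mathcal T}$ over any arc of $\mathcal T$ is at least the chord of that arc. Moreover $\sum_{\mathcal T}\int\omega_{\mathcal T}=O(M^2\Lambda)$. Let $n_{\mathcal T}(t)$ be the number of arcs of $\mathcal T$ that contain the parameter $t$, so that $\sum_{\mathcal T}n_{\mathcal T}(t)=O(m)$.

The steps assigned to these $n_{\mathcal T}(t)$ arcs all join two opposite cones with apex $\gamma(t)$. The axis is the chord of the root, and the half-angle is $O(1/M)$. Their levels lie among $n_{\mathcal T}(t)+O(\log M)$ consecutive integers. By Lemma \ref{lem:cone}, the assigned steps cost at most
\[
C\sum_{\mathcal T}\int\omega_{\mathcal T}(t)\Bigl(1+\frac{n_{\mathcal T}(t)}M\Bigr)dt=O\bigl((M^2+m/M)\Lambda\bigr).
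\]
Since $M=\lceil m^{1/3}\rceil$, the theorem follows.
\end{proof}

\end{document}
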